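# The sharp constant for joints with multiplicities in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N(p)$ be the number of non-coplanar triples through a point $p$ among $L$ lines in $\mathbb F^3$. We prove that $\sum_p N(p)^{1/2}\le L^{3/2}/\sqrt3$ over every field, and that $1/\sqrt3$ is the best constant valid for all fields. The best previous constant was $1$. The method also improves the known constant in every higher dimension, and applies to algebraic curves. A related construction disproves, already over $\mathbb R$, the conjecture of Yu and Zhao that three families of lines form at most $\sqrt{2L_1L_2L_3}$ multijoints.

## 1. Introduction

Let $\mathbb F$ be a field, let $d\ge2$, and let $\mathcal L$ be a multiset of $L$ lines in $\mathbb F^d$. For a point $p$, let $m(p)$ be the number of lines of $\mathcal L$ through $p$. Let $N(p)$ be the number of unordered $d$-tuples of these lines with linearly independent directions. The point $p$ is a *joint* if $N(p)>0$, and $J$ denotes the set of joints.

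### Previous results

Answering a question of Carbery, Iliopoulou [I1, I2] proved that
$$\sum_{p\in J}N(p)^{1/(d-1)}\le C\,L^{d/(d-1)} \tag{1}$$
for sets of lines in $\mathbb R^3$, with an unspecified constant $C$. This strengthens the Guth–Katz joints theorem [GK]. Zhang [Z] proved (1) for all fields and dimensions. The exponents are optimal, so the remaining question is the constant.

The best previous value is $C=1$, due to Tidor, Yu and Zhao [TYZ, Theorem 1.10(b)]. Chao and Yu [CY1] proved a sharp inequality for a different, entropic multiplicity, from which they also recover (1) with $C=1$.

Without multiplicities the problem is solved. Yu and Zhao [YZ] proved $|J|\le\frac{\sqrt2}{3}L^{3/2}$ for $d=3$, with an analogue for every $d$. Chao and Yu [CY1] showed that the lines cut out by generic hyperplanes are exactly extremal.

A *multijoint* of three families of $L_1,L_2,L_3$ lines in $\mathbb F^3$ is a joint formed by one line from each family. Yu and Zhao proved that there are at most $\sqrt{6L_1L_2L_3}$ multijoints, and conjectured the bound $\sqrt{2L_1L_2L_3}$ [YZ, Theorem 3.2 and Conjecture 3.3]. Chao and Yu [CY2] proved the corresponding bound for rainbow triangles in graphs, which model configurations cut out by generic planes.

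### New results

For $m\ge d$ put
$$\kappa(m)=\prod_{i=1}^{d-2}\Big(1-\frac im\Big)\in(0,1].$$

**Theorem 1.** For every field $\mathbb F$ and every multiset of $L$ lines in $\mathbb F^d$,
$$\sum_{p\in J}\left(\frac{N(p)}{\kappa(m(p))}\right)^{1/(d-1)}\le\left(\frac{L^d}{d}\right)^{1/(d-1)}.$$
In particular (1) holds with $C=d^{-1/(d-1)}$. For $d=3$,
$$\sum_{p\in J}N(p)^{1/2}\le\sum_{p\in J}\left(\frac{N(p)}{1-1/m(p)}\right)^{1/2}\le\frac{L^{3/2}}{\sqrt3}. \tag{2}$$

When every joint lies on exactly $d$ lines, this is the sharp bound of Yu and Zhao. Section 7 extends Theorem 1 to algebraic curves.

Let $c(\mathbb F)$ be the least constant in (1) for finite sets of distinct lines in $\mathbb F^3$.

**Theorem 2.**

(a) If $\mathbb F$ contains arbitrarily large finite fields, then $c(\mathbb F)=1/\sqrt3$. This includes every algebraically closed field of positive characteristic.

(b) For sets of lines in $\mathbb R^3$ with at most four lines through each joint, the best constant is exactly $1/2$.

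(c) We have $1/2\le c(\mathbb R)<1/\sqrt3$.

So the best constant depends on the field. Since $1/2>\sqrt2/3$, generic planes are not extremal once multiplicities are counted, even over $\mathbb R$.

**Theorem 3.** The Yu–Zhao multijoints conjecture is false.

(a) For every $n\ge1$ there are three disjoint sets of $4n^2$ lines in $\mathbb R^3$ with at least $12n^3=\frac32\sqrt{L_1L_2L_3}$ multijoints.

(b) There is a configuration in $\mathbb R^3$ with at least $\sqrt{\frac83L_1L_2L_3}$ multijoints, and one in $\mathbb C^3$ with at least $\sqrt{3L_1L_2L_3}$.

We do not determine $c(\mathbb R)$ or the best multijoints constant, and we do not claim that $d^{-1/(d-1)}$ is optimal for $d\ge4$.

The proof of Theorem 1 uses the framework of [YZ], in which orders of vanishing are shifted from joint to joint and then balanced. There and in [TYZ], the cost of a joint is estimated using just $d$ of the lines through it. The new ingredient is Lemma 4, which uses all these lines at once.

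## 2. A local dimension bound

For $v\in\mathbb F^d\setminus\{0\}$ and $g\in\mathbb F[x_1,\dots,x_d]$, let $\deg_v g$ be the degree in $t$ of the polynomial $g(x+tv)$, with $\deg_v0=-\infty$. Note that $\deg_v(gh)=\deg_vg+\deg_vh$.

Let $v_1,\dots,v_m$ be nonzero vectors spanning $\mathbb F^d$, not necessarily distinct. Let $N$ be the number of $d$-subsets of $\{1,\dots,m\}$ that index a basis. For $\beta\in\mathbb Z_{\ge0}^m$ define
$$V(\beta)=\{g:\ \deg_{v_j}g<\beta_j\text{ for all }j\}.$$

**Lemma 4.** With $s=\sum_j\beta_j$,
$$\dim V(\beta)\le A\,(s+m)^d,\qquad\text{where } A=\frac{\kappa(m)}{d\cdot d!\,N}.$$

Spaces of this kind arise in the theory of power ideals [AP]. Restricting to a hyperplane is a classical way to estimate their dimension; see [CHT] for the setting of fat points. Here we choose the hyperplane by an averaging argument.

*Proof.* We use induction on $s$. If some $\beta_j=0$, then $V(\beta)=0$. So assume all $\beta_j\ge1$.

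Let $\mathcal I$ be the family of $(d-1)$-subsets that index independent vectors. For $I\in\mathcal I$, let $H_I$ be the hyperplane they span, with defining linear form $\lambda_I$. Let $\chi_I\in\{0,1\}^m$ be the indicator of $\{j:v_j\notin H_I\}$, and let $\delta_I$ be the size of this set. Then $1\le\delta_I\le m$.

Consider the restriction map $g\mapsto g(\sum_{i\in I}u_iv_i)$ on $V(\beta)$. Each polynomial in its image has degree less than $\beta_i$ in $u_i$. So the image has dimension at most $\beta^I:=\prod_{i\in I}\beta_i$. The kernel consists of the multiples of $\lambda_I$ in $V(\beta)$. Since $\deg_{v_j}\lambda_I=\chi_I(j)$, the kernel equals $\lambda_IV(\beta-\chi_I)$. Hence
$$\dim V(\beta)\le\dim V(\beta-\chi_I)+\beta^I. \tag{3}$$

Every basis arises in exactly $d$ ways as $I\cup\{j\}$ with $v_j\notin H_I$, so
$$\sum_{I\in\mathcal I}\delta_I=dN.$$
Maclaurin's inequality for elementary symmetric polynomials gives
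$$\sum_{I\in\mathcal I}\beta^I\le\binom m{d-1}\Big(\frac sm\Big)^{d-1}=\frac{\kappa(m)\,s^{d-1}}{(d-1)!}.$$
Comparing these two sums, some $I\in\mathcal I$ satisfies $\beta^I\le dA\,\delta_I\,s^{d-1}$. For this $I$, (3) and the induction hypothesis give
$$\dim V(\beta)\le A\big[(s+m-\delta_I)^d+d\,\delta_I\,s^{d-1}\big]\le A(s+m)^d.$$
The last step uses $s\le s+m-\delta_I$ and the binomial theorem. ∎

## 3. Proof of Theorem 1

Write $z_+=\max(z,0)$, and let $\operatorname{ord}_pf$ be the order of vanishing of $f$ at $p$. The next lemma is a variant of [YZ, Lemma 2.1] that keeps every line through each point.

**Lemma 5.** Let $X$ be a nonempty set of joints, and let $\mathcal L(X)$ be the multiset of lines of $\mathcal L$ that meet $X$. Let $n\ge1$, $\alpha_p$ ($p\in X$) and $\tau_\ell$ ($\ell\in\mathcal L(X)$) be integers, and put $\beta_{p\ell}=(\alpha_p-\tau_\ell)_+$. Suppose that
$$\sum_{p\in X\cap\ell}\beta_{p\ell}\ge n\qquad\text{for every }\ell\in\mathcal L(X). \tag{4}$$
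Let $V_p$ be the space $V((\beta_{p\ell})_{\ell\ni p})$ defined by the directions of the lines through $p$. Then
$$\binom{n+d-1}{d}\le\sum_{p\in X}\dim V_p.$$

*Proof.* Let $P$ be the space of polynomials of degree less than $n$. It has dimension $\binom{n+d-1}{d}$. For $k\in\mathbb Z$ put
$$F_k=\{f\in P:\ \operatorname{ord}_pf\ge\alpha_p+k\text{ for all }p\in X\}.$$
Then $F_k=P$ for very negative $k$, and $F_k=0$ for large $k$.

For $f\in F_k$, let $f_p$ be the homogeneous part of degree $\alpha_p+k$ of $f(p+x)$, taken to be $0$ if that degree is negative. The linear map $f\mapsto(f_p)_{p\in X}$ on $F_k$ has kernel $F_{k+1}$.

We claim that $f_p\in V_p$. Assume $f\ne0$ and fix a line $\ell\ni p$. Choose affine coordinates $(x_1,y)$, with $y=(x_2,\dots,x_d)$, in which $p=0$ and $\ell=\{y=0\}$. Write
$$f=\sum_\omega c_\omega(x_1)\,y^\omega,$$
and choose $\omega$ with $c_\omega\ne0$ and $r=|\omega|$ minimal.

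At each $p'\in X\cap\ell$, the univariate polynomial $c_\omega$ vanishes to order at least $(\alpha_{p'}+k-r)_+$. Its degree is less than $n$, so
$$\sum_{p'\in X\cap\ell}\big(\alpha_{p'}-(r-k)\big)_+<n.$$
By (4), this forces $r-k>\tau_\ell$. Every monomial of $f_p$ has degree at least $r$ in $y$. Its degree in $x_1$ is therefore at most
$$\alpha_p+k-r<\alpha_p-\tau_\ell\le\beta_{p\ell}.$$
This proves the claim.

Thus $\dim(F_k/F_{k+1})\le\sum_p\dim(V_p)_{\alpha_p+k}$, where $(V_p)_j$ is the space of homogeneous elements of $V_p$ of degree $j$. Summing over $k$ proves the lemma. ∎

The next lemma chooses the shifts.

**Lemma 6.** Consider a finite bipartite multigraph with parts $X,Y$ and positive vertex weights $\sigma_p$ ($p\in X$) and $w_\ell$ ($\ell\in Y$). Suppose that the two parts have equal total weight, and that each subset of $X$ has weight at most that of its neighbourhood. Then there are real numbers $a_p,t_\ell$ with the following property. If each edge between $p$ and $\ell$ gets the value $(a_p-t_\ell)_+$, then the values at every vertex sum to the weight of that vertex.

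*Proof.* By the max-flow min-cut theorem, there are nonnegative edge values $b_e$ with the required sums. Minimise $\frac12\sum_e b_e^2$ over the compact polytope of all such choices.

The constraints are linear, so the Karush–Kuhn–Tucker conditions hold at the minimiser. They give real multipliers $a_p,t_\ell$ and $\nu_e\ge0$ with
$$b_e=a_p-t_\ell+\nu_e,\qquad\nu_eb_e=0$$
for each edge $e$ between $p$ and $\ell$. Hence $b_e=(a_p-t_\ell)_+$. ∎

*Proof of Theorem 1.* Assume $J\neq\emptyset$. Put
$$\theta_p=\left(\frac{N(p)}{\kappa(m(p))}\right)^{1/(d-1)},\qquad \rho=\max_{\emptyset\ne X\subseteq J}\frac{\sum_{p\in X}\theta_p}{|\mathcal L(X)|}.$$
Then $\sum_{p\in J}\theta_p\le\rho L$, so it suffices to prove $\rho^{d-1}\le L/d$.

Fix a set $X$ attaining the maximum. Apply Lemma 6 to the incidence graph between $X$ and $\mathcal L(X)$, with $\sigma_p=\theta_p/\rho$ and $w_\ell=1$. Its hypotheses hold by the choice of $X$ and $\rho$. We obtain numbers $b_{p\ell}=(a_p-t_\ell)_+$ with
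$$\sum_{p\in X\cap\ell}b_{p\ell}=1,\qquad\sum_{\ell\ni p}b_{p\ell}=\sigma_p.$$

For $n\ge1$ set $\alpha_p=\lceil na_p\rceil$ and $\tau_\ell=\lfloor nt_\ell\rfloor$. Then $nb_{p\ell}\le\beta_{p\ell}\le nb_{p\ell}+2$, so (4) holds. Lemmas 5 and 4 give
$$\binom{n+d-1}{d}\le\sum_{p\in X}\frac{\big(n\sigma_p+3m(p)\big)^d}{d\cdot d!\;\theta_p^{\,d-1}}.$$
Divide by $n^d$ and let $n\to\infty$. This yields
$$d\le\sum_{p\in X}\frac{\sigma_p^d}{\theta_p^{\,d-1}}=\rho^{1-d}\sum_{p\in X}\sigma_p=\rho^{1-d}|\mathcal L(X)|\le\rho^{1-d}L,$$
as required. ∎

## 4. Sharpness: proof of Theorem 2(a)

Let $q$ be any prime power. We take the lines whose directions lie on a conic and fold them by a two-to-one map that keeps them straight. Define maps of $\mathbb F_q^3$ by
$$\pi(x,y,u)=(x,\ y,\ xy+u-u^2),\qquad\iota(x,y,u)=(x,\ y,\ 1-u).$$
The nonempty fibres of $\pi$ are the orbits of the involution $\iota$.

Let $U=\{(x,y,u):2u\ne1\}$, so that $|U|\ge q^3-q^2$. The map $\iota$ preserves $U$ and has no fixed point there. The Jacobian determinant of $\pi$ is $1-2u$, which is nonzero on $U$.

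Call a direction $v=(a,b,c)$ *null* if $ab=c^2$. Up to scaling, the null directions are $(0,1,0)$ and $(1,s^2,s)$ for $s\in\mathbb F_q$. Any three of these $q+1$ directions are independent, by the Vandermonde determinant. There are $q^2(q+1)$ lines with null direction. The identity
$$\pi(z+tv)=\pi(z)+t\,D\pi_z(v)+t^2\,(0,0,ab-c^2)$$
shows that $\pi$ maps each null line through a point $z\in U$ onto a line with direction $D\pi_z(v)$.

Let $\mathcal L$ be the set of images of the null lines that meet $U$. The involution $\iota$ permutes these null lines. It fixes none of them: a fixed line would contain two distinct points $z$ and $\iota z$, and so would have the non-null direction $(0,0,1)$. Since $\pi\circ\iota=\pi$, we get
$$L\le\tfrac12q^2(q+1).$$

Each of the $|U|/2$ points of $\pi(U)$ has $N\ge\binom{q+1}3$, because $D\pi_z$ is invertible for $z\in U$. Therefore
$$\frac{\sum_pN(p)^{1/2}}{L^{3/2}}\ \ge\ \frac{\frac12(q^3-q^2)\binom{q+1}{3}^{1/2}}{\big(\frac12q^2(q+1)\big)^{3/2}}\ \longrightarrow\ \frac1{\sqrt3}\qquad(q\to\infty).$$
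These lines extend to any field containing $\mathbb F_q$. Together with (2), this proves Theorem 2(a). ∎

## 5. Real configurations

In this section and the next we work in projective space. A finite real or complex configuration becomes affine once we choose a generic plane at infinity.

### Proof of Theorem 2(b)

If $m(p)\le4$ for every joint, then (2) gives the constant $\sqrt{3/4}/\sqrt3=1/2$.

For the lower bound we use cosets on an elliptic curve, a device familiar from the orchard problem (see [GT]). Let $E$ be the curve $Y^2=X^3-X$, so that $E(\mathbb R)\cong\mathbb R/\mathbb Z\times\mathbb Z/2$. Embed $E$ in $\mathbb P^3$ by $[1:X:Y:X^2]$. Its plane sections are exactly the effective divisors of degree four whose points sum to zero.

By duality, each $u\in E(\mathbb R)$ gives a plane $\Pi_u\subset\mathbb{RP}^3$, and:

- any three distinct planes $\Pi_u$ meet in exactly one point;
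- four distinct planes have a common point if and only if their indices sum to zero;
- no five distinct planes have a common point.

Fix $n\ge1$ and a subgroup $G\cong\mathbb Z/2n\times\mathbb Z/2$ of $E(\mathbb R)$, of order $k=4n$. Choose $t\in E(\mathbb R)$ with $2t\notin G$. For $x,y\in G$ put
$$A_x=\Pi_{t+x},\qquad B_y=\Pi_{-t-y},\qquad\ell_{xy}=A_x\cap B_y.$$
The $2k$ planes are distinct. The $k^2$ lines are also distinct, since no three planes share a line. A point on $a$ of the planes $A_x$ and $b$ of the planes $B_y$ has $a+b\le4$, so it lies on $ab\le4$ lines.

Call $(x,x',y,y')\in G^4$ *admissible* if
$$x+x'=y+y',\qquad x\ne x',\qquad y\ne y'.$$
In that case $A_x,A_{x'},B_y,B_{y'}$ meet at a point $p$, which lies on exactly the four lines
$$\ell_{xy},\quad\ell_{x'y},\quad\ell_{xy'},\quad\ell_{x'y'}. \tag{5}$$

Any three of these lines are non-coplanar. By symmetry it suffices to check the first three. The lines $\ell_{xy}$ and $\ell_{xy'}$ span $A_x$, and $\ell_{x'y}\not\subset A_x$ because $A_x\cap A_{x'}\cap B_y$ is a point. Thus $N(p)=4$.

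No five planes meet, so each such $p$ comes from exactly four admissible quadruples. There are at least $k^3-2k^2$ admissible quadruples. Hence
$$\sum_pN(p)^{1/2}\ge2\cdot\frac{k^3-2k^2}{4}=\Big(\frac12-\frac1k\Big)L^{3/2}.$$
Letting $n\to\infty$ completes the proof. ∎

### Proof of Theorem 2(c)

The lower bound follows from (b). For the upper bound we use the following result.

**Proposition** (Iliopoulou [I1, Proposition 1.2]). There is an absolute constant $C_0$ such that, for any set of $L$ lines in $\mathbb R^3$ and all positive integers $K,k$,
$$\#\{p:\ K\le N(p)<2K,\ k\le m(p)<2k\}\cdot K^{1/2}\le C_0\big(L^{3/2}k^{-1/2}+Lk^{-1}K^{1/2}\big).$$

Let $M\geq 4$ be a power of two and let $0<\varepsilon<1$. Split $S=\sum_pN(p)^{1/2}$ into three parts:

- $S_1$, over the joints with $m(p)<M$;
- $S_2$, over those with $M\le m(p)\le\varepsilon L$;
- $S_3$, over the remaining joints.

Sum the proposition over powers of two $K\le8k^3$, and then over powers of two $k\in[M,\varepsilon L]$. This gives
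$$S_2\le C_1\big(M^{-1/2}\log M+\varepsilon^{1/2}\big)L^{3/2}$$
with $C_1$ absolute. Fix $\varepsilon$ and then $M$, independently of the lines, so that
$$S_2\le0.01L^{3/2}\qquad\text{and}\qquad\binom R2\le\frac M{100},\quad\text{where }R=\lceil2/\varepsilon\rceil.$$

If $S_3\neq0$, then $L\ge M$. Any $r$ distinct points satisfy $\sum m(p)\le L+\binom r2$, since two points share at most one line. If $R$ joints contributed to $S_3$, we would get $2L<1.01L$. So fewer than $R$ contribute, and they satisfy $\sum m(p)\le1.01L$. Since $N(p)\le m(p)^3/6$,
$$S_3\le(1.01L)^{3/2}/\sqrt6<0.42L^{3/2}.$$

Now suppose $S\ge\frac12L^{3/2}$. Then $S_1\ge0.07L^{3/2}$. Using $(1-1/m)^{-1/2}\ge1+\frac1{2m}$ in (2), we obtain
$$S+\frac{S_1}{2M}\le\frac{L^{3/2}}{\sqrt3}.$$
Therefore $c(\mathbb R)\le\max\{\frac12,\ \frac1{\sqrt3}-\frac{0.035}{M}\}<\frac1{\sqrt3}$. ∎

## 6. Multijoints: proof of Theorem 3

**(a)** Take the lines $\ell_{xy}$ of Section 5. Write $\mathbb F_4=\{0,1,\zeta,1+\zeta\}$, and choose a surjective homomorphism $\phi:G\to(\mathbb F_4,+)$. Give $\ell_{xy}$ the colour
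$$\phi(x)+\zeta\,\phi(y)\in\mathbb F_4.$$
Each of the four colour classes has $k^2/4=4n^2$ lines.

There are $\frac34k^3$ quadruples with $x+x'=y+y'$ and $s:=\phi(x+x')\ne0$. For these, $\phi(x')=\phi(x)+s$ and $\phi(y')=\phi(y)+s$. In particular they are admissible, so they determine $\frac3{16}k^3=12n^3$ distinct points.

If $\ell_{xy}$ has colour $c$, then the four lines (5) have colours
$$c,\qquad c+s,\qquad c+\zeta s,\qquad c+(1+\zeta)s.$$
These colours are all different, and any three of the lines are non-coplanar. So all $12n^3$ points are multijoints of any three colour classes. Finally, $12n^3=\frac32(4n^2)^{3/2}$ and $\frac32>\sqrt2$.

**(b)** The point sets below are classical: the projectivised root system $F_4$, and part of Klein's configuration of 60 points.

*The real example.* Identify $\mathbb{RP}^3$ with $\mathbb H^\times/\mathbb R^\times=SO(3)$, where $\mathbb H$ denotes the quaternions. For $u\in\{\mathbf i,\mathbf j,\mathbf k\}$, the projective line $T_u$ spanned by $1$ and $u$ is the group of rotations about the axis $u$.

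Let $\Omega$ be the rotation group of the cube $[-1,1]^3$. Then $|\Omega|=24$ and $|\Omega\cap T_u|=4$. So for each $u$, the cosets $gT_u$ with $g\in\Omega$ form a family of six lines.

Each $g\in\Omega$ is a multijoint of these three families, because $g,g\mathbf i,g\mathbf j,g\mathbf k$ is a basis of $\mathbb H$. This gives $24$ multijoints, and $24^2=\frac83\cdot6^3$.

*The complex example.* Let $\gamma_1,\dots,\gamma_4$ be Dirac matrices, that is, pairwise anticommuting complex $4\times4$ matrices with $\gamma_i^2=1$. For a nonempty proper subset $S$ of $\{1,2,3,4\}$, let $\gamma_S$ be the product $\prod_{i\in S}\gamma_i$, rescaled so that $\gamma_S^2=1$. Then
$$\gamma_S\gamma_T=(-1)^{|S||T|-|S\cap T|}\gamma_T\gamma_S.$$

Each $\gamma_S$ anticommutes with some $\gamma_j$, so it has trace zero. Its two eigenspaces are therefore lines in $\mathbb{CP}^3$. Let $\mathcal L_i$ consist of these lines for all $S$ with $|S|=i$. Then $L_1\le8$, $L_2\le12$ and $L_3\le8$.

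There are twelve pairs $(a,T)$ with $a\in T$ and $|T|=3$. For each pair, $\gamma_a$ and $\gamma_T$ commute, and $\gamma_a\gamma_T=\pm\gamma_{T\setminus\{a\}}$. So each of the four projections $\frac14(1\pm\gamma_a)(1\pm\gamma_T)$ has trace one. Their images are the vertices of a tetrahedron in $\mathbb{CP}^3$. The three edges at each vertex are eigenlines of $\gamma_a$, $\gamma_{T\setminus\{a\}}$ and $\gamma_T$, so each vertex is a multijoint.

Distinct matrices $\gamma_a$ anticommute, and so do distinct matrices $\gamma_T$ with $|T|=3$. Anticommuting involutions have no common eigenvector, so the twelve tetrahedra have disjoint vertex sets. This gives $48$ multijoints, and $48^2=3\cdot8\cdot12\cdot8$. ∎

## 7. Algebraic curves

Iliopoulou [I1, I2] extended her theorem to real curves of bounded degree. Tidor, Yu and Zhao [TYZ] proved (1) with $C=1$ for joints at smooth points of curves of total degree $L$. Theorem 1 extends to this setting, and singular points are allowed.

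**Theorem 7.** Let $\mathbb F$ be algebraically closed, and consider a finite multiset of irreducible curves in $\mathbb F^d$ of total degree $L$. At each point $p$, list the distinct lines of the tangent cone of each curve through $p$. Define $m(p)$ and $N(p)$ from the combined list. Then the inequality of Theorem 1 holds.

*Proof.* Let $e_{p\gamma}$ be the number of tangent lines of $\gamma$ at $p$, so that $e_{p\gamma}\le\operatorname{mult}_p\gamma$. Follow Section 3, replacing $|\mathcal L(X)|$ by the total degree of the curves that meet $X$. In Lemma 6, take $w_\gamma=\deg\gamma$ and join $p$ to $\gamma$ by $e_{p\gamma}$ edges. Give each tangent line of $\gamma$ at $p$ the parameter $\beta_{p\gamma}=(\alpha_p-\tau_\gamma)_+$. Condition (4) becomes
$$\sum_{p\in X\cap\gamma}e_{p\gamma}\beta_{p\gamma}\ge n\deg\gamma.$$

Only the claim $f_p\in V_p$ in Lemma 5 needs a new proof. Let $0\ne f\in F_k$ and put $r=\min_{z\in\gamma}\operatorname{ord}_zf$. Define the Hasse derivatives of $f$ by $f(x+z)=\sum_\omega f^{(\omega)}(x)z^\omega$. Those of order less than $r$ vanish on $\gamma$, while some derivative $h$ of order $r$ does not.

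At a point $p'$, the intersection multiplicity of $\gamma$ with $\{h=0\}$ is at least $\operatorname{mult}_{p'}\gamma\cdot\operatorname{ord}_{p'}h$. Since $\deg h<n$, Bézout's theorem gives
$$\sum_{p'\in X\cap\gamma}e_{p'\gamma}(\alpha_{p'}+k-r)_+<n\deg\gamma.$$
As before, this forces $r-k>\tau_\gamma$.

Choose coordinates $(x_1,y)$ in which $p=0$ and a given tangent line of $\gamma$ at $p$ is $\{y=0\}$. For $|\omega|<r$, the form $(f_p)^{(\omega)}$ is either zero or the lowest-degree form of $f^{(\omega)}$ at $p$. In both cases it vanishes on the tangent cone of $\gamma$. Hence every monomial of $f_p$ has degree at least $r$ in $y$. Its degree in $x_1$ is then at most $\alpha_p+k-r<\beta_{p\gamma}$, as required. ∎
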